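# The maximal class of Keisler's order under diamond and square

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\kappa$ be a regular uncountable cardinal, and assume $\diamondsuit_\kappa$, $\square_\kappa$ and $2^\kappa=\kappa^+$. We construct a regular ultrafilter on $\kappa$ that saturates exactly the countable theories without $\mathrm{SOP}_2$. Consequently, under this hypothesis, and in particular if $V=L$, a countable theory is maximal in Keisler's order if and only if it has $\mathrm{SOP}_2$.

## 1. Introduction

All theories are complete and countable, with infinite models. A regular ultrafilter $\mathcal U$ on $\kappa$ *saturates* $T$ if $\mathfrak A^\kappa/\mathcal U$ is $\kappa^+$-saturated for some, equivalently every, $\mathfrak A\models T$ [9]. In Keisler's order, $T_0\trianglelefteq T_1$ means that every regular ultrafilter saturating $T_1$ also saturates $T_0$. Keisler [9] showed that there is a maximal class, consisting of the theories saturated only by good ultrafilters. Characterizing this class model-theoretically is a central problem of the subject.

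A theory has $\mathrm{SOP}_2$ if there are a formula $\varphi(x,y)$ and parameters $(b_\eta)_{\eta\in\omega^{<\omega}}$ such that the formulas $\varphi(x,b_\eta)$ are consistent along each branch and pairwise inconsistent at incomparable nodes.

### Previous results

- Shelah proved that theories with the strict order property are maximal [17], and later that $\mathrm{SOP}_3$ suffices [18]. Malliaris and Shelah proved that $\mathrm{SOP}_2$ suffices, and conjectured the converse [13]. It is now known that $\mathrm{SOP}_1$, $\mathrm{SOP}_2$ and $\mathrm{SOP}_3$ are equivalent for theories, by Mutchnik [16] and Chernikov [1].
- Low simple theories are not maximal (Ulrich [20]). If there is a supercompact cardinal, no simple theory is maximal (Malliaris and Shelah [14]).
- For the finer interpretability order $\trianglelefteq^*_1$, maximality is equivalent to $\mathrm{SOP}_2$ under instances of GCH. This combines work of Džamonja and Shelah [3], Shelah and Usvyatsov [19], and Malliaris and Shelah [15]. Ulrich [21] extended it to $\trianglelefteq^*_{\aleph_1}$. These proofs build models rather than ultrafilters, and give no non-maximality result for Keisler's order.

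To my knowledge, no non-simple theory was known to be non-maximal in Keisler's order, even consistently.

### New results

Let $(H_\kappa)$ be the statement that $\kappa$ is regular and uncountable, $2^\kappa=\kappa^+$, and both $\diamondsuit_\kappa$ and $\square_\kappa$ hold.

**Theorem A.** *Assume $(H_\kappa)$. There is a regular ultrafilter $\mathcal U$ on $\kappa$ such that, for every theory $T$,*
$$\mathcal U\text{ saturates }T\iff T\text{ does not have }\mathrm{SOP}_2 .$$

**Corollary B.** *If $(H_\kappa)$ holds for some $\kappa$, then the maximal class of Keisler's order consists exactly of the theories with $\mathrm{SOP}_2$. In particular, this holds if $V=L$, and also if GCH holds and $\aleph_3$ is not Mahlo in $L$.*

**Corollary C (ZFC).** *A theory has $\mathrm{SOP}_2$ if and only if it is maximal in Keisler's order in every forcing extension.*

Thus the Malliaris–Shelah conjecture is consistent relative to ZFC alone, and their maximality theorem cannot be extended in ZFC to any further theory. I do not prove the conjecture in ZFC, or from GCH alone.

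The ultrafilter of Theorem A saturates non-simple theories, so it is flexible [10], but it is not good. Flexible ultrafilters that are not good, the subject of a question of Dow [2], were previously obtained from measurable cardinals [11, 12]. Theorem A gives one on $\omega_1$ in $L$.

### Method

We build $\mathcal U$ in $\kappa^+$ steps, as in Keisler's construction of good ultrafilters [8], while ensuring that one fixed family $(R_{\alpha\beta})$ never acquires a multiplicative refinement. To do this, each intermediate filter is equipped with an auxiliary structure, a *strong system* (§2).

Section 3 gives a combinatorial condition, tameness, under which a multiplicative refinement can be added to a strong system. Section 4 uses Kim-independence to verify this condition for types in $\mathrm{NSOP}_1$ theories. Section 5 handles limits of cofinality $\kappa$ by Jensen's method of guessing and sealing counterexamples.

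In §§2–4 we assume only that $\kappa$ is regular and $\kappa^{\aleph_0}=\kappa$. This follows from $(H_\kappa)$.

## 2. Systems

A *forest* is a finite subset of $\kappa$ with a strict partial order $\prec$, contained in the usual order, such that the predecessors of each point form a chain. Let $I$ be the set of forests. It has size $\kappa$, and our ultrafilter will live on $I$. For $\alpha<\beta<\kappa$, put
$$R_{\alpha\beta}=\{i\in I:\alpha\prec\beta\text{ in }i\}.$$

A *word* in a set of letters is an element of the free commutative monoid on that set. Multiplicities of letters matter.

**Definition 2.1.** A *system* $\mathbb S$ consists of a set of $\kappa$ letters, a set $[x]\subseteq I$ for each letter $x$, and a set $C$ of words, called *consistent*. The letters include $t_{\alpha\beta}$ and $f_{\alpha\beta}$ for $\alpha<\beta<\kappa$, with
$$[t_{\alpha\beta}]=R_{\alpha\beta},\qquad [f_{\alpha\beta}]=I\setminus R_{\alpha\beta}.$$
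For a word $q$, let $[q]$ be the intersection of the sets assigned to its letters, with $[1]=I$. A word is *true* if it contains no letter $f_{\alpha\beta}$. We require:

1. every divisor of a consistent word is consistent;
2. every true word is consistent;
3. $|[q]|=\kappa$ for every consistent $q$.

The sets $[g]$, for true $g$, generate a proper filter $\mathcal F(\mathbb S)$ on $I$.

**Definition 2.2.** For a word $r$ and a set of words $D$, write $r\lhd D$ if, for every word $q$ and every $n\ge1$,
$$qr^n\in C\ \Longrightarrow\ qd^n\in C\text{ for some }d\in D .$$
We call such a relation a *cover*. A system $\mathbb S'$ *extends* $\mathbb S$ if it contains the letters of $\mathbb S$ with the same assigned sets, agrees with $\mathbb S$ on the consistency of old words, and satisfies every cover of $\mathbb S$.

Extension is transitive. The union of a chain of extensions of length less than $\kappa^+$ is a system extending every member of the chain.

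**Definition 2.3.** A *test* is a sequence $(g_\beta)_{\beta\in S}$ of true words, where $S\subseteq\kappa$ is unbounded. A *root* for the test is a true word $r$, together with an ordinal $\alpha_0<\kappa$, such that
$$r\lhd\{g_\beta f_{\alpha\beta}:\beta\in S,\ \beta>\gamma\}\qquad\text{whenever }\alpha_0\le\alpha\le\gamma<\kappa .$$
A system is *strong* if every test has a root.

A root for a subsequence of a test is a root for the test. Roots remain roots in extensions.

**Lemma 2.4.** *If $\mathbb S$ is strong, there are no sets $B_\alpha\in\mathcal F(\mathbb S)$, for $\alpha<\kappa$, such that $B_\alpha\cap B_\beta\subseteq R_{\alpha\beta}$ for all $\alpha<\beta$.*

*Proof.* Given sets $B_\beta\in\mathcal F(\mathbb S)$, choose true words $g_\beta$ with $[g_\beta]\subseteq B_\beta$. Let $(r,\alpha)$ be a root for this test. Since $g_\alpha r\in C$, there is $\beta>\alpha$ with $g_\alpha g_\beta f_{\alpha\beta}\in C$. Hence $B_\alpha\cap B_\beta\not\subseteq R_{\alpha\beta}$. ∎

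**Lemma 2.5.** *There is a strong system $\mathbb S_0$ in which*
$$f_{\alpha\beta}\,t_{\beta\gamma}\lhd\{f_{\alpha\gamma}\}\qquad(\alpha<\beta<\gamma<\kappa).\tag{1}$$

*Proof.* Use only the letters $t_{\alpha\beta},f_{\alpha\beta}$, and let $q\in C$ mean $[q]\ne\emptyset$. Adding isolated points to a forest shows that every nonempty $[q]$ has size $\kappa$. True words are satisfied by chains. So this is a system, and (1) follows from $R_{\alpha\gamma}\cap R_{\beta\gamma}\subseteq R_{\alpha\beta}$.

Given a test $(g_\beta)_{\beta\in S}$, choose finite sets $u_\beta\supseteq\{0,1,\beta\}$ containing all indices occurring in $g_\beta$. Shrink $S$ so that these form a $\Delta$-system with kernel $u$. Let $r$ be the product of all $t_{\zeta\zeta'}$ with $\zeta<\zeta'$ in $u$, and let $\alpha_0=\max u+1$.

Suppose $i\in[qr^n]$ and $\alpha_0\le\alpha\le\gamma$. Choose $\beta\in S$ above $\gamma$ such that $u_\beta\setminus u$ lies above $\gamma$, all points of $i$, and all indices in $q$. Attach $u_\beta\setminus u$ to $i$ as a chain immediately above $\max u$. The resulting forest lies in $[q]\cap[g_\beta]$, and $\alpha$ is not a predecessor of $\beta$ in it. Thus $q(g_\beta f_{\alpha\beta})^n\in C$. ∎

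From now on all systems extend $\mathbb S_0$, and so satisfy (1).

We next define compatibility of a word with an arbitrary $X\subseteq I$. Say that a word $s$ *forces* $X$ if $|[y]\cap X|=\kappa$ for every word $y$ with $ys\in C$. Put
$$C(X)=\{q: qs\in C\text{ for some }s\text{ forcing }X\}.$$

**Lemma 2.6.**

(a) *$C(X)$ is closed under divisors and increases with $X$, and $C(I)=C$. If $q\in C(X)$, then $|[q]\cap X|=\kappa$.*

(b) *If $r\lhd D$ and $qr^n\in C(X)$ with $n\ge 1$, then $qd^n\in C(X)$ for some $d\in D$.*

(c) *If $qh\in C(X)$, then $q\in C(X\cap[h])$. In particular, if $X\in\mathcal F(\mathbb S)$, then $C(X)$ contains every true word.*

(d) *If $q_1\cdots q_l\in C(X_1\cup\dots\cup X_l)$, then $q_j\in C(X_j)$ for some $j$.*

*Proof.* Parts (a) and (b) are immediate from the definitions. For (c), note that if $s$ forces $X$, then $hs$ forces $X\cap[h]$.

For (d) it suffices to treat $l=2$. Let $s$ force $X_1\cup X_2$, with $q_1q_2s\in C$, and suppose the conclusion fails. Then $q_2s$ does not force $X_1$, so there is $y_1$ with $y_1q_2s\in C$ and $|[y_1]\cap X_1|<\kappa$. Next, $y_1s$ does not force $X_2$, so there is $y_2$ with $y_1y_2s\in C$ and $|[y_2]\cap X_2|<\kappa$. The word $y_1y_2$ contradicts the choice of $s$. ∎

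Call a set $D$ of words *dense* if, for every true $h$ and every $m\ge1$, there is $d\in D$ with $(hd)^m\in C$.

**Lemma 2.7.** *Let $\mathbb S$ be strong.*

(a) *(Deciding.) For every $X\subseteq I$, there is a strong extension whose filter contains $X$ or $I\setminus X$.*

(b) *(Sealing.) For every dense $D$, there is a strong extension with a true letter $x$ such that $x\lhd D$.*

*Proof.* In each case we add one true letter $x$. Below, $q$ ranges over old words and $m\ge1$.

(a) One of $C(X)$ and $C(I\setminus X)$ contains all true words. Otherwise the product of two counterexamples would contradict Lemma 2.6(d). Say it is $C(X)$. Put $[x]=X$, and declare $qx^m$ consistent exactly when $q\in C(X)$. This is an extension by Lemma 2.6(a),(b).

(b) Put $[x]=I$, and declare $qx^m$ consistent exactly when $qd^m\in C$ for some $d\in D$. True words are consistent by density. An old cover is preserved by applying it with the witness $d$ held fixed. Finally, if $d$ witnesses the consistency of $qx^{j+n}$, where $j\ge0$ and $n\ge1$, then $qx^jd^n$ is consistent. So $x\lhd D$.

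In either extension, every test has a subsequence of the form $(g_\beta x^j)$, with $j$ fixed and each $g_\beta$ old. If $(r,\alpha_0)$ is a root for $(g_\beta)$, then $(rx^j,\alpha_0)$ is a root for this subsequence. ∎

## 3. Adding multiplicative refinements

An *array* in a system $\mathbb S$ is a family of sets
$$X_n(u)\in\mathcal F(\mathbb S)\qquad(n\ge1,\ u\in[P]^{<\omega}),$$
where $1\le|P|\le\kappa$, which is decreasing in both $n$ and $u$ and has $X_n(\emptyset)=I$. Write $C_n(u)=C(X_n(u))$.

A *direction* is a uniform ultrafilter $\mathcal E$ on $\kappa$ together with a sequence $(u_\beta)_{\beta<\kappa}$ of subsets of $P$ of bounded finite size.

**Definition 3.1.** An array is *admissible* if for every direction there is $a\in P$ with the following property. For every test $(g_\beta)_{\beta\in S}$ with $S\in\mathcal E$, and every $n\ge1$, there are $k\ge1$, a true word $r$ and $\alpha_0<\kappa$ such that, for all words $q$, all $v\in[P]^{\le n}$ and all $\alpha\ge\alpha_0$,
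$$(qr)^k\in C_k(v\cup\{a\})\ \Longrightarrow\ (qg_\beta f_{\alpha\beta})^n\in C_n(v\cup u_\beta)\text{ for unboundedly many }\beta\in S .$$

The next lemma does not assume that $\mathbb S$ is strong. We use it both to realize types and to restore strongness at limit stages.

**Lemma 3.2.** *Given an admissible array in $\mathbb S$, there are a strong extension $\mathbb S'$ and sets $Y_{a,n}\in\mathcal F(\mathbb S')$, for $a\in P$ and $n\ge1$, with the following property. For each $i\in I$ there are a finite $u\subseteq P$ and $m\ge|u|$ such that*
$$i\in X_m(u),\qquad\text{and}\qquad i\in Y_{a,n}\ \Longrightarrow\ a\in u\text{ and }n\le m.\tag{2}$$

*Proof.* **The sets.** There are at most $\kappa$ sets of the form $[q]\cap X_n(v)$. By a recursion of length $\kappa$, choose pairwise disjoint sets $I_{u,m}\subseteq I$, for finite $u\subseteq P$ and $m\ge\max(1,|u|)$, so that each $I_{u,m}$ contains $\kappa$ points of every such set of size $\kappa$. Put
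$$Y_{a,n}=\bigcup\{I_{u,m}\cap X_m(u):a\in u,\ m\ge n\}.$$
Then (2) holds, with $u=\emptyset$ when $i$ belongs to no $Y_{a,n}$.

**The letters.** A *growth function* is a nondecreasing $F:\omega\to\omega$ with $F(n)>n$ for all $n$. Add a true letter
$$\rho=(a,\ell,F,(r_n)_{n\ge1})$$
for every $a\in P$, integer $\ell\ge1$, growth function $F$, and sequence of old true words $r_n$ with $r_n$ dividing $r_{n+1}$. There are $\kappa^{\aleph_0}=\kappa$ such letters. Put $[\rho]=Y_{a,\ell}$.

For a word $w$ in the new letters, define:

- $u(w)$, the set of first coordinates of its letters;
- $\ell(w)$, the sum of their second coordinates, with multiplicity;
- $F_w$, the pointwise maximum of their growth functions and $n\mapsto n+1$;
- $r_n(w)$, the product of their words $r_n$, with multiplicity;
- $J(w)=F_w^{\ell(w)}(1)$, where the exponent denotes iteration.

Note that $J(w)>\ell(w)\ge|u(w)|$. For an old word $q$, define
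$$qw\in C'\iff (q\,r_J(w))^J\in C_J(u(w)),\quad\text{where }J=J(w).\tag{3}$$

For $w=1$ this says $q\in C$. All the quantities above are monotone in $w$, so $C'$ is closed under divisors. It contains all true words by Lemma 2.6(c). If $qw\in C'$, then $[q]\cap X_J(u(w))$ has size $\kappa$. Its intersection with $I_{u(w),J}$ also has size $\kappa$, and is contained in $[qw]$. Finally, an old cover $r\lhd D$ holds in $C'$ with exponent $n$ by Lemma 2.6(b), applied with exponent $nJ$. So $\mathbb S'$ extends $\mathbb S$.

**Strongness.** Consider a test $(g_\beta w_\beta)_{\beta\in S}$, with $g_\beta$ old and $w_\beta$ a word in the new letters. We may assume that $\ell(w_\beta)=\ell$ is constant. Choose unbounded sets $S\supseteq S_0\supseteq S_1\supseteq\cdots$ such that $F_{w_\beta}(n)$ is constant for $\beta\in S_n$. Let $\mathcal E$ be a uniform ultrafilter containing every $S_n$. Apply admissibility to $\mathcal E$ and $u_\beta=u(w_\beta)$, with $u_\beta=\emptyset$ outside $S$, to obtain $a\in P$.

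For each $n\ge1$, apply the property of $a$ to the test $(g_\beta r_n(w_\beta))_{\beta\in S_n}$ and the integer $n^2$. This gives $k_n$, a true word $s_n$ and an ordinal $\alpha_n$. Enlarging the words, assume that $s_n$ divides $s_{n+1}$. Choose a growth function $F$ such that $F(n)\ge k_n$ for $n\ge 1$, and $F(n)\ge F_{w_\beta}(n)$ for all $n$ and $\beta\in S_n$. We claim that
$$\rho=(a,\ell+1,F,(s_n)_{n\ge1}),\qquad\alpha_0=\sup_{n\ge1}\alpha_n$$
is a root.

Suppose $qw\rho^m\in C'$, with $m\ge1$, and let $\alpha\ge\alpha_0$. Put
$$H=F_{w\rho},\qquad L=\ell(w)+m(\ell+1),\qquad n=H^{L-1}(1).$$
Then $n\ge L\ge\max(m,|u(w)|)$, and $J(w\rho^m)=H(n)\ge\max(n,k_n)$. By (3),
$$(q\,r_n(w)\,s_n)^{k_n}\in C_{k_n}(u(w)\cup\{a\}).$$
Hence, for unboundedly many $\beta\in S_n$,
$$\bigl(q\,r_n(w)\,g_\beta\,r_n(w_\beta)\,f_{\alpha\beta}\bigr)^{n^2}\in C_{n^2}(u(w)\cup u(w_\beta)).\tag{4}$$

Fix such a $\beta$, and put $w'=ww_\beta^m$. Then $\ell(w')=L-m\le L-1$. Also $F_{w'}\le H$ on $[0,n]$, because $\beta\in S_j$ for all $j\le n$. By induction, $F_{w'}^j(1)\le H^j(1)\le n$ for $j\le L-1$. Thus $J':=J(w')\le n$.

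Since $mJ'\le n^2$, the word $\bigl(q\,g_\beta^mf_{\alpha\beta}^m\,r_{J'}(w')\bigr)^{J'}$ divides the word in (4). It therefore lies in $C_{J'}(u(w'))$. By (3), $qw(g_\beta w_\beta f_{\alpha\beta})^m\in C'$, as required. ∎

The following sufficient condition for admissibility mentions only the filter.

**Definition 3.3.** An array is *tame* if for every direction there is $a\in P$ with the following property. For every $n\ge1$ there are $k,l\ge1$ such that, for every $S\in\mathcal E$, there are $\beta_0,\dots,\beta_{l-1}\in S$ and $H\in\mathcal F(\mathbb S)$ with
$$X_k(v\cup\{a\})\cap H\subseteq\bigcup_{j<l}X_n(v\cup u_{\beta_j})\qquad\text{for all }v\in[P]^{\le n}.\tag{5}$$

**Lemma 3.4.** *In a strong system, every tame array is admissible.*

*Proof.* Fix a direction, and take $a$ from tameness. Given a test $(g_\beta)_{\beta\in S}$ with $S\in\mathcal E$, and $n\ge1$, take the corresponding $k,l$. For each $\xi<\kappa$, choose $\beta^\xi_0,\dots,\beta^\xi_{l-1}\in S\setminus(\xi+1)$ and a true word $h_\xi$ such that (5) holds with $H=[h_\xi]$. Let $(r,\alpha_0)$ be a root for the test
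$$g'_\xi=h_\xi\prod_{j<l}g_{\beta_j^\xi}\,t_{\xi\beta_j^\xi}\qquad(\xi<\kappa).$$
Put $k'=\max(k,nl)$.

Suppose $|v|\le n$, $\alpha\ge\alpha_0$ and $(qr)^{k'}\in C_{k'}(v\cup\{a\})$. By Lemma 2.6(a),(b), for unboundedly many $\xi>\alpha$,
$$(qg'_\xi f_{\alpha\xi})^{nl}\in C_k(v\cup\{a\}).$$
For each $j<l$, use (1) and Lemma 2.6(b) to replace a factor $(f_{\alpha\xi}t_{\xi\beta^\xi_j})^n$ by $f_{\alpha\beta^\xi_j}^n$. Passing to a divisor gives
$$h_\xi\prod_{j<l}\bigl(q\,g_{\beta^\xi_j}f_{\alpha\beta^\xi_j}\bigr)^n\in C_k(v\cup\{a\}).$$
By (5) and Lemma 2.6(c),(d), some $\beta=\beta_j^\xi>\xi$ satisfies $(qg_\beta f_{\alpha\beta})^n\in C_n(v\cup u_\beta)$. So $k',r,\alpha_0$ are as required. ∎

## 4. Types in NSOP₁ theories

Fix an $\mathrm{NSOP}_1$ theory $T$ in a language $\mathcal L$, and a model $\mathfrak A\models T$. If $N$ is a tuple from $\mathfrak A^I$, let $N[i]$ be its value at $i$. If $\theta$ is a sentence with parameters in $\mathfrak A^I$, let $\|\theta\|$ be the set of coordinates at which it holds.

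**Proposition 4.1.** *Let $\mathbb S$ be strong. Let $M\models T$ have as its universe a subset of $\mathfrak A^I$ of size at most $\kappa$. Suppose $\|\theta\|\in\mathcal F(\mathbb S)$ for every $\mathcal L(M)$-sentence $\theta$ true in $M$. Then for every $p\in S_1(M)$ there are a strong extension $\mathbb S'$ and $c\in\mathfrak A^I$ such that $\|\psi(c)\|\in\mathcal F(\mathbb S')$ for all $\psi\in p$.*

The proof occupies this section.

### 4.1. Kim-independence

Write $a\downarrow_Nb$ for Kim-independence over a model $N$. In an $\mathrm{NSOP}_1$ theory, this means that $\operatorname{tp}(a/Nb)$ contains no formula that Kim-divides over $N$. The relation is invariant and monotone, and has finite character. For fixed $N,b$, it is expressed by a partial type in $a$.

A *coheir sequence over $N$* is an $N$-indiscernible sequence $(b_j)_{j<\omega}$ such that each $\operatorname{tp}(b_j/Nb_{<j})$ is finitely satisfiable in $N$. Such a sequence is a Morley sequence in a global type finitely satisfiable in $N$.

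We use the following theorems of Kaplan and Ramsey. The first four are from [6] (see also [7, §2.1]), and the last is part of the main theorem of [7]. Bases are models. Tuples may be infinite, by finite character and compactness.

- **(K1)** The relation $\downarrow$ is symmetric. If $\operatorname{tp}(a/Nb)$ is finitely satisfiable in $N$, then $a\downarrow_Nb$.
- **(K2) Kim's lemma and the chain condition.** Let $\bar b$ be a coheir sequence over $N$. If all $b_j$ have the same type over $Na$, then $a\downarrow_Nb_0$. Conversely, if $a\downarrow_Nb_0$, there is $\bar b'\equiv_N\bar b$ such that $a\downarrow_N\bar b'$ and $b'_j\equiv_{Na}b_0$ for all $j$.
- **(K3) Extension.** If $a\downarrow_Nb$, then for any $d$ there is $a'\equiv_{Nb}a$ with $a'\downarrow_Nbd$.
- **(K4) Independence theorem.** If $c\equiv_Nc'$, $c\downarrow_NA$, $c'\downarrow_NB$ and $A\downarrow_NB$, then $\operatorname{tp}(c/NA)\cup\operatorname{tp}(c'/NB)$ is consistent.
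- **(K5) Transitivity.** If $N\prec O$, $c\downarrow_NO$ and $c\downarrow_Ob$, then $c\downarrow_NOb$.

### 4.2. Good configurations

Choose an ultrafilter $\mathcal D$ on $M$ whose average type over $M$ is $p$. Write $\forall^{\mathcal D}x$ for "for $\mathcal D$-almost all $x$". In $\omega$ steps, expand $M$ to a structure $M^*$ in a countable language $\mathcal L^*$, with Skolem functions, whose $\emptyset$-definable relations are closed under $\forall^{\mathcal D}$.

Work in a monster model $\mathfrak C^*\succ M^*$, and use its reduct as the monster model of $T$. A *hull* is the Skolem hull of a small set in $\mathfrak C^*$. Types, indiscernibility and independence refer to $\mathcal L$ unless $\mathcal L^*$ is indicated. We write $\operatorname{tp}^*$ for $\mathcal L^*$-types.

The scheme
$$\varphi(x_0,\dots,x_k,\bar y)\longmapsto\forall^{\mathcal D}x_k\cdots\forall^{\mathcal D}x_0\,\varphi$$
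defines a global $\mathcal L$-type $\mathbf q(x_0,x_1,\dots)$, by $\mathcal L^*$-formulas without parameters. Let $\mathbf p$ be its restriction to $x_0$, so that $\mathbf p|M=p$. If $N\subseteq B$ are hulls and $\bar c\models\mathbf q|B$, then
$$\bar c\text{ is a coheir sequence over }B,\qquad\text{and}\qquad\bar c\downarrow_NB.\tag{6}$$
Indeed, indiscernibility is clear from the scheme. Finite satisfiability follows by replacing the outermost $\forall^{\mathcal D}$ by $\exists$ and finding a witness in $B$. Finally, definability of $\mathbf q$ makes $\operatorname{tp}(B/N\bar c)$ finitely satisfiable in $N$, so (K1) applies.

For an $\omega$-tuple $a$, let $N_a$ be its hull, enumerated as $(t(a))_t$, where $t$ ranges over the $\mathcal L^*$-terms. Let $\Sigma$ be the space of complete $\mathcal L^*$-types of $\omega$-tuples over $\emptyset$. For $\tau=\operatorname{tp}^*(a)$ and $\bar c\models\mathbf q|N_a$, put
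$$\Pi_\tau=\operatorname{tp}(\bar c,N_a),\qquad\pi_\tau=\operatorname{tp}(c_0,N_a).$$
These types depend only on $\tau$. For each formula $\varphi$, the set $\{\tau:\varphi\in\Pi_\tau\}$ is clopen.

A *piece* is a pair $\mathbf n=(\tau,N)$, where $\tau\in\Sigma$ and $N$ is any tuple, indexed by the $\mathcal L^*$-terms, in a model of $T$. An $\omega$-tuple $a$ from $\mathfrak C^*$ gives the piece $\mathbf n(a)=(\operatorname{tp}^*(a),N_a)$. If $b$ is a finite list of $\omega$-tuples, then $\mathbf n(b)$ and $N_b$ denote the corresponding lists.

A list of $e\ge1$ pieces $\mathbf n_s=(\tau_s,N_s)$ in one model has a *configuration*
$$z(\mathbf n_1,\dots,\mathbf n_e)=\bigl(\tau_1,\dots,\tau_e;\ \operatorname{tp}(N_1,\dots,N_e)\bigr).$$
The space $Z_e$ of configurations is the product of $\Sigma^e$ with a type space of $T$. It is compact, metrizable and zero-dimensional.

Call the configuration *good* if, after realizing it in the monster model, there are an element $c$ and a model $O\supseteq N_1\cup\dots\cup N_e$ such that
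$$(c,N_s)\models\pi_{\tau_s}\quad\text{and}\quad c\downarrow_{N_s}O\qquad(1\le s\le e).$$
The first condition ensures that $N_s$ enumerates a model. Goodness is preserved by deleting, permuting or repeating pieces. Let $G_e\subseteq Z_e$ be the set of good configurations.

**Lemma 4.2.** *$G_e$ is closed.*

*Proof.* By (6), (K1) and (K2), goodness is equivalent to the existence of a model $O\supseteq\bigcup_sN_s$, an element $c$, and sequences $\bar c^s$ such that
$$(\bar c^s,N_s)\models\Pi_{\tau_s}\qquad\text{and}\qquad c^s_j\equiv_Oc\ \text{ for all }s,j.$$
These are first-order conditions in a language with additional constants and a predicate for an elementary submodel $O$. Since $\Pi_\tau$ depends continuously on $\tau$, the lemma follows by compactness. ∎

The next lemma is the main model-theoretic step.

**Lemma 4.3.** *Let $a$ be an $\omega$-tuple and $N=N_a$. Let $(b_j)_{j<\omega}$ be $\mathcal L^*$-indiscernible over $N$, where $b_j=(b_j^1,\dots,b_j^m)$ is a list of $\omega$-tuples. Assume that each $\operatorname{tp}^*(b_{\ge j}/Nb_{<j})$ is finitely satisfiable in $N$.*

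*Suppose $\bar{\mathbf n}$ is a list of $e\ge0$ pieces in the monster model and $z(\bar{\mathbf n},\mathbf n(a))$ is good. Then for every open $V\supseteq G_{e+m}$, there is $j$ with $z(\bar{\mathbf n},\mathbf n(b_j))\in V$.*

*Proof.* Suppose not, and let $c,O$ witness goodness. By Ramsey's theorem and compactness, replace the sequence by one indexed by $\mathbb Q$ that is $\mathcal L^*$-indiscernible over $O$. We keep its $\mathcal L^*$-EM-type over $N$, and the closed condition $z(\bar{\mathbf n},\mathbf n(b_j))\notin V$.

Replace $O$ by the hull of $O\cup\{b_j:j>0\}$. By (K3) and (K5), we can choose $c$ so that $c,O$ still witness goodness. The sequence $(b_j)_{j<0}$ is $\mathcal L^*$-indiscernible over the new $O$.

For $j<0$, let $O_j$ be the hull of $Ob_j$, enumerated uniformly in $j$. Along any increasing $\omega$-sequence of negative indices, the $O_j$ form a coheir sequence over $O$. To see finite satisfiability, replace the greatest negative index in a formula by a sufficiently small positive index.

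Choose sets $J_0<J_1<\cdots$ of negative rationals, each of order type $\omega$. The hulls of $Nb_{J_k}$ form a coheir sequence over $N$ that is indiscernible over $O$. Let $B$ be the hull of $Nb_{J_0}$. By (K2), $O\downarrow_NB$.

*Independence over the new pieces.* We have $c\models\mathbf p|N$ and $c\downarrow_NO$. By (K1) and (K2), there is $\bar c'\models\mathbf q|N$ with $\bar c'\downarrow_NO$, all of whose terms realize $\operatorname{tp}(c/O)$. By (6) and (K4), there is $\bar c''\models\mathbf q|B$ all of whose terms realize $\operatorname{tp}(c/O)$. By Ramsey's theorem and compactness, we may take $\bar c''$ indiscernible over $OB$.

Since $\bar c''$ is a coheir sequence over $B$, (K2) and (K1) give $c''_0\downarrow_BO$. Use (K3) to choose $c^*\equiv_{OB}c''_0$ independent over $B$ from the hull of $OB$. For $j\in J_0$, every $N_{b_j^s}$ is a hull contained in $B$. So (6) and (K5) show that $c^*$ realizes, for every $j\in J_0$, the partial type
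$$x\equiv_Oc,\qquad x\models\mathbf p|N_{b^s_j},\qquad x\downarrow_{N_{b^s_j}}O_j\qquad(1\le s\le m).\tag{7}$$

*Independence over the old pieces.* By indiscernibility, (7) has the form $\Theta(x,O_j)$ for a single partial type $\Theta$. Ramsey's theorem and compactness give an element $c^{**}$ realizing (7) for all $j\in J_0$, such that all $O_j$ with $j\in J_0$ have the same type over $Oc^{**}$. By (K2), $c^{**}\downarrow_OO_j$. Since $c^{**}\equiv_Oc$, (K5) gives $c^{**}\downarrow_{N'}O_j$ for every piece $(\tau',N')$ of $\bar{\mathbf n}$.

Together with (7), this shows that $c^{**},O_j$ witness the goodness of $z(\bar{\mathbf n},\mathbf n(b_j))$. This contradicts $V\supseteq G_{e+m}$. ∎

### 4.3. Proof of Proposition 4.1

**The array.** For each $e\ge1$, choose clopen sets $V^e_1\supseteq V^e_2\supseteq\cdots$ with intersection $G_e$. Enumerate the $\mathcal L$-formulas in the variables of $\pi_\tau$ as $(\varphi_j)_{j<\omega}$. The configurations for which
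$$\{\varphi_j(x,N_s):j<n,\ 1\le s\le e,\ \varphi_j\in\pi_{\tau_s}\}\text{ is consistent}\tag{8}$$
form a clopen set containing $G_e$. We may therefore assume that (8) holds throughout $V^e_n$.

Let $P=M^\omega$, so $|P|\le\kappa$. For $a\in P$ and $i\in I$, define the piece $\mathbf n^i(a)=(\operatorname{tp}^*(a),N_a[i])$ in $\mathfrak A$. Put
$$X_n(u)=\{i\in I: z(\mathbf n^i(\bar a))\in V^e_n\text{ for all }1\le e\le n\text{ and }\bar a\in u^e\}.$$

For every $\bar a\in P^e$, the configuration $z(\mathbf n(\bar a))$ is good. By (6), this is witnessed by $O=M$ and any $c\models p$. With the $\tau_s$ fixed, membership in $V^e_n$ is expressed by one $\mathcal L$-formula. Hence $X_n(u)\in\mathcal F(\mathbb S)$, and we have an array.

**Tameness.** Fix a direction $\mathcal E,(u_\beta)$. For some $m\ge1$, choose lists $d_\beta\in P^m$ such that $d_\beta$ includes all members of $u_\beta$. Choose $(b_j)_{j<\omega}$ so that, for $\mathcal L^*(M)$-formulas $\varphi$,
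$$\models\varphi(b_0,\dots,b_j)\iff\forall^{\mathcal E}\beta_j\cdots\forall^{\mathcal E}\beta_0\ \ M^*\models\varphi(d_{\beta_0},\dots,d_{\beta_j}).\tag{9}$$
This sequence is $\mathcal L^*$-indiscernible over $M$, and each $\operatorname{tp}^*(b_{\ge j}/Mb_{<j})$ is finitely satisfiable in $M$. Closing under witnesses in $\omega$ steps gives a countable hull $N=N_a\subseteq M$, with $a\in P$, over which the sequence satisfies the hypotheses of Lemma 4.3. We show that this $a$ works.

Let $\bar\sigma\in\Sigma^m$ list the $\mathcal L^*$-types of the entries of $b_0$. Fix $n$. For $e\le n$, let $W_e\subseteq Z_{e+m}$ consist of the configurations in which every selection of $e'$ pieces, with $1\le e'\le n$ and repetitions allowed, has its configuration in $V_n^{e'}$. This set is clopen and contains $G_{e+m}$.

By Lemma 4.3 and compactness, there are $k>n$, $l\ge1$, and an $\mathcal L$-formula $\theta$ true of $(N,N_{b_0},\dots,N_{b_{l-1}})$, with the following property.

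> $(*)$ In any model of $T$, let $\bar{\mathbf n}$ be a list of $e\le n$ pieces. Suppose that $z(\bar{\mathbf n},(\operatorname{tp}^*(a),N'))\in V_k^{e+1}$ and that $\theta(N',B_0,\dots,B_{l-1})$ holds. Then $z(\bar{\mathbf n},(\bar\sigma,B_j))\in W_e$ for some $j<l$.

Here $(\bar\sigma,B_j)$ denotes the corresponding list of $m$ pieces. Indeed, if no $k,l,\theta$ worked, compactness would give a counterexample in which the first configuration is good, $(N',B_0,B_1,\dots)$ has the same type as $(N,N_{b_0},N_{b_1},\dots)$, and the conclusion fails for every $j$. After an automorphism, this contradicts Lemma 4.3.

The finitely many sets $W_e$ are clopen. So membership in them is unchanged when $\bar\sigma$ is replaced by any point of a sufficiently small neighbourhood of $\bar\sigma$. For $\mathcal E$-almost all $\beta$, the list of $\mathcal L^*$-types of the entries of $d_\beta$ lies in this neighbourhood.

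Given $S\in\mathcal E$, use (9) to choose such indices $\beta_0,\dots,\beta_{l-1}\in S$ with
$$M\models\theta(N,N_{d_{\beta_0}},\dots,N_{d_{\beta_{l-1}}}).$$
Let $H\in\mathcal F(\mathbb S)$ be the set of coordinates at which this sentence holds. Suppose $|v|\le n$ and $i\in X_k(v\cup\{a\})\cap H$. Let $\bar v$ enumerate $v$. Applying $(*)$ in $\mathfrak A$ gives $j<l$ with $z(\mathbf n^i(\bar v),\mathbf n^i(d_{\beta_j}))\in W_{|v|}$. Hence $i\in X_n(v\cup u_{\beta_j})$. This proves (5).

**Realizing $p$.** By Lemmas 3.4 and 3.2, there are a strong extension $\mathbb S'$ and sets $Y_{a,n}\in\mathcal F(\mathbb S')$ satisfying (2). Write each $\psi\in p$ as $\varphi_j(x,N_a)$, with $a\in P$ and $\varphi_j\in\pi_{\operatorname{tp}^*(a)}$, and put $Y_\psi=Y_{a,j+1}$.

For each $i$, (2) and (8) show that the formulas $\psi$ with $i\in Y_\psi$, evaluated at $i$, form a finite consistent set. Let $c(i)\in\mathfrak A$ realize it. Then $\|\psi(c)\|\supseteq Y_\psi$ for every $\psi\in p$. ∎

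## 5. The construction

Assume $(H_\kappa)$, and fix the following two sequences.

- A diamond sequence $A_\delta\subseteq\delta^3$, for $\delta<\kappa$. For every $A\subseteq\kappa^3$, the set of $\delta$ with $A\cap\delta^3=A_\delta$ is stationary.
- A square sequence $K_\xi$, for limit $\xi<\kappa^+$. Each $K_\xi$ is club in $\xi$ and has order type at most $\kappa$. If $\zeta<\xi$ is a limit point of $K_\xi$, then $K_\zeta=K_\xi\cap\zeta$.

A *task* is either a subset of $I$ or a triple $(\mathfrak A,M,p)$ as follows: $\mathfrak A$ is a model of an $\mathrm{NSOP}_1$ theory with universe $\omega$, the model $M\equiv\mathfrak A$ has universe a subset of $\mathfrak A^I$ of size at most $\kappa$, and $p\in S_1(M)$. Up to renaming symbols there are $2^\kappa=\kappa^+$ tasks. Assign a task to each non-limit ordinal below $\kappa^+$, so that every task occurs cofinally often.

We build a continuous chain of extensions $(\mathbb S_\xi)_{\xi<\kappa^+}$, starting from Lemma 2.5, such that $\mathbb S_\xi$ is strong whenever $\operatorname{cf}(\xi)\ne\kappa$. As soon as $\mathbb S_\xi$ is defined, fix a surjection $\epsilon_\xi$ from $\kappa$ onto its set of words. We obtain $\mathbb S_{\xi+1}$ as follows.

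**Case 1: $\xi$ is not a limit.** If the task is a set, decide it by Lemma 2.7(a). If it is a triple satisfying the hypotheses of Proposition 4.1, apply that proposition. Otherwise put $\mathbb S_{\xi+1}=\mathbb S_\xi$.

**Case 2: $\xi$ is a limit of cofinality less than $\kappa$.** Every test in $\mathbb S_\xi$ has an unbounded subsequence lying in an earlier strong system, so $\mathbb S_\xi$ is strong. Enumerate $K_\xi$ increasingly as $(\xi_\zeta)_{\zeta<\delta}$, where $\delta<\kappa$. Put
$$D_\xi=\{\epsilon_{\xi_\zeta}(\iota)\,f_{\alpha\delta}:(\zeta,\iota,\alpha)\in A_\delta\}.$$
If $D_\xi$ is dense in $\mathbb S_\xi$, seal it by Lemma 2.7(b). Otherwise put $\mathbb S_{\xi+1}=\mathbb S_\xi$.

**Case 3: $\operatorname{cf}(\xi)=\kappa$.** Lemma 5.1 below shows that the trivial array, with $|P|=1$ and every $X_n(u)=I$, is admissible in $\mathbb S_\xi$. Let $\mathbb S_{\xi+1}$ be the strong extension given by Lemma 3.2.

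**Lemma 5.1.** *Suppose the construction has reached $\mathbb S_\eta$, where $\operatorname{cf}(\eta)=\kappa$. For every test $(g_\beta)_{\beta\in S}$ in $\mathbb S_\eta$ and every $n\ge1$, there are a true word $r$, $k\ge1$ and $\alpha_0<\kappa$ such that, for all words $q$ and all $\alpha\ge\alpha_0$,*
$$(qr)^k\in C\ \Longrightarrow\ (qg_\beta f_{\alpha\beta})^n\in C\text{ for unboundedly many }\beta\in S .$$

*Proof.* Suppose this fails for some test and some $n$. List the pairs $(r,k)$ as $(r_\nu,k_\nu)_{\nu<\kappa}$, with each pair occurring unboundedly often. For each $\nu$, choose a word $q_\nu$ and ordinals $\nu\le\alpha_\nu\le\gamma_\nu<\kappa$ such that
$$(q_\nu r_\nu)^{k_\nu}\in C,\tag{10}$$
$$(q_\nu g_\beta f_{\alpha_\nu\beta})^n\notin C\qquad\text{for all }\beta\in S\text{ above }\gamma_\nu.\tag{11}$$

Enumerate $K_\eta$ increasingly as $(\eta_\zeta)_{\zeta<\kappa}$, and write $q_\nu=\epsilon_{\eta_{\zeta_\nu}}(\iota_\nu)$. Put
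$$A=\{(\zeta_\nu,\iota_\nu,\alpha_\nu):\nu<\kappa\}.$$
Let $S^*$ be the set of limit $\delta<\kappa$ such that $A\cap\delta^3=A_\delta$ and $\zeta_\nu,\iota_\nu,\gamma_\nu<\delta$ for all $\nu<\delta$. This set is stationary. For $\delta\in S^*$, coherence of the square sequence and the inequalities $\alpha_\nu\ge\nu$ give
$$D_{\eta_\delta}=\{q_\nu f_{\alpha_\nu\delta}:\nu<\delta\}.$$

Suppose first that $D_{\eta_\delta}$ was dense in $\mathbb S_{\eta_\delta}$ for some $\delta\in S^*$. Then Case 2 added a true letter $x\lhd D_{\eta_\delta}$, and this cover persists in $\mathbb S_\eta$. Choose $\beta\in S$ above $\delta$. The word $(g_\beta t_{\delta\beta}x)^n$ is true, so for some $\nu<\delta$,
$$(g_\beta\,t_{\delta\beta}\,q_\nu\,f_{\alpha_\nu\delta})^n\in C .$$
By (1), $(q_\nu g_\beta f_{\alpha_\nu\beta})^n\in C$. This contradicts (11).

Therefore, for every $\delta\in S^*$, there are a true word $h_\delta$ of $\mathbb S_{\eta_\delta}$ and $m_\delta\ge1$ such that
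$$(h_\delta q_\nu f_{\alpha_\nu\delta})^{m_\delta}\notin C\qquad\text{for all }\nu<\delta.\tag{12}$$
By continuity, $h_\delta$ is a word of $\mathbb S_{\eta_\zeta}$ for some $\zeta<\delta$. By Fodor's lemma, there is a stationary $S'\subseteq S^*$ on which both $\zeta$ and $m_\delta=m$ are constant.

The test $(h_\delta)_{\delta\in S'}$ lies in the strong system $\mathbb S_{\eta_\zeta+1}$. Let $(r,\alpha_0)$ be a root for it. This remains a root in $\mathbb S_\eta$. Choose $\nu\ge\alpha_0$ with $(r_\nu,k_\nu)=(r,m)$. By (10), $q_\nu^mr^m\in C$. Hence there is $\delta\in S'$ with $\delta>\alpha_\nu\ge\nu$ and
$$q_\nu^m(h_\delta f_{\alpha_\nu\delta})^m\in C .$$
This contradicts (12). ∎

This completes the construction.

## 6. Proofs of the main results

**Proof of Theorem A.** Let $\mathcal U=\bigcup_{\xi<\kappa^+}\mathcal F(\mathbb S_\xi)$. This is a proper filter, and every subset of $I$ has been decided, so it is an ultrafilter. It is regular, because it contains all the sets $R_{\alpha,\alpha+1}$ and each forest belongs to only finitely many of them. Any $\kappa$ members of $\mathcal U$ belong to $\mathcal F(\mathbb S_\xi)$ for all sufficiently large $\xi$.

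Suppose $T$ does not have $\mathrm{SOP}_2$. By Mutchnik's theorem [16], $T$ is $\mathrm{NSOP}_1$. Let $\mathfrak A\models T$ have universe $\omega$. Any $1$-type over at most $\kappa$ parameters in $\mathfrak A^I/\mathcal U$ extends to a complete type $p$ over an elementary submodel $M$ of size at most $\kappa$. Identify the elements of $M$ with representatives in $\mathfrak A^I$. The hypotheses of Proposition 4.1 hold at all sufficiently late non-limit stages, and $(\mathfrak A,M,p)$ is the task at one of them. The function $c$ obtained there realizes $p$ modulo $\mathcal U$. Thus $\mathcal U$ saturates $T$.

Now suppose $\varphi(x,y)$ has $\mathrm{SOP}_2$ in $T$, and let $\mathfrak A\models T$. Every forest $i$ embeds as a partial order into $\omega^{<\omega}$. So we can choose tuples $b_\alpha(i)$ in $\mathfrak A$, for $\alpha\in i$, such that the formulas $\varphi(x,b_\alpha(i))$ are consistent along chains of $i$ and pairwise inconsistent at incomparable points. For $\alpha\notin i$, choose $b_\alpha(i)$ arbitrarily.

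Every $R_{\alpha\beta}$ belongs to $\mathcal U$, so $\{\varphi(x,b_\alpha):\alpha<\kappa\}$ is finitely satisfiable in $\mathfrak A^I/\mathcal U$. If $c$ realized it, the sets
$$B_\alpha=\{i:\alpha\in i\text{ and }\mathfrak A\models\varphi(c(i),b_\alpha(i))\}$$
would belong to $\mathcal U$ and satisfy $B_\alpha\cap B_\beta\subseteq R_{\alpha\beta}$. They would all belong to the filter of one strong system, contradicting Lemma 2.4. So $\mathcal U$ does not saturate $T$.

Finally, transfer $\mathcal U$ to $\kappa$ along a bijection $I\to\kappa$. ∎

**Proof of Corollary B.** Theories with $\mathrm{SOP}_2$ are maximal by [13]. If $T$ does not have $\mathrm{SOP}_2$, the ultrafilter of Theorem A saturates $T$ but not $\operatorname{Th}(\mathbb Q,<)$. So $T$ is not maximal.

If $V=L$, then $(H_{\aleph_1})$ holds by Jensen [5]. GCH implies $\diamondsuit_{\aleph_2}$ [4], and $\square_{\aleph_2}$ holds unless $\aleph_3$ is Mahlo in $L$ [5]. This gives $(H_{\aleph_2})$ in the remaining case. ∎

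**Proof of Corollary C.** Having $\mathrm{SOP}_2$ is absolute, so the forward implication follows from [13]. For the converse, it suffices by Corollary B to force $(H_{\aleph_1})$.

First add a Cohen subset of $\omega_1$ with countable conditions, which forces $\diamondsuit_{\aleph_1}$. Then add a Cohen subset of $\omega_2$ with conditions of size at most $\aleph_1$, which forces $2^{\aleph_1}=\aleph_2$. Finally, add a $\square_{\aleph_1}$-sequence by initial segments. The last two steps add no $\omega_1$-sequences of ordinals, so they preserve what has already been arranged. ∎
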